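\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{coro}{Corollary}[section]
\newenvironment{proof}{\trivlist\item[\hskip\labelsep{\bf Proof.}]}{\hfill$\square$\endtrivlist}
\newcommand{\sgn}{{\rm sgn}}

\title{Rigidity and Density of Hyperbolicity for Unimodal Mappings of Arbitrary Criticality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study families $x\mapsto\varphi(|x|)+c$ in which $x\varphi''/\varphi'$ is positive and non-increasing. They include $|x|^\ell+c$ for every real $\ell>1$, as well as families with a flat critical point. We show that a non-periodic kneading sequence determines the parameter and that hyperbolic parameters are dense. In particular, for every finite or infinite criticality, each infinitely renormalizable combinatorial type is realized exactly once. The proof takes place entirely on the real line.
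\end{abstract}

\section{Introduction}
\subsection{Overview of the problem.}
The theory of universality for unimodal maps has two sides. In the phase space, one wants the renormalizations of a map to converge. In the parameter space, one first has to know that the combinatorics singles out one map of the family. This property is called {\em rigidity}. When it holds for all non-periodic kneading sequences, hyperbolic maps are dense in the family.

For $x^2+c$, rigidity in bounded type is due to Sullivan~\cite{Su}. The general case is the theorem of Graczyk--\'Swi\c atek~\cite{GS} and Lyubich~\cite{Ly}. Kozlovski, Shen and van Strien~\cite{KSS} covered all even degrees. These proofs rest on quasiconformal deformations of a holomorphic map, and no such map is available for $|x|^\ell+c$ unless $\ell$ is an even integer.

Much less is known for other exponents. Martens~\cite{Ma} constructed periodic points of renormalization for all $\ell>1$. Gorbovickis and Yampolsky~\cite{GY} established the renormalization picture in bounded type for $\ell$ close to an even integer. Levin and \'Swi\c atek~\cite{LS}, following Eckmann and Wittwer~\cite{EW}, let $\ell$ tend to infinity along the reals. They showed that the fixed points of renormalization converge to a unique map with a flat critical point, and straightened that map to one of the form $\exp(-c(z-a)^{-2})$. Their argument works because the limit is again a holomorphic covering.

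A weaker property than rigidity is the monotonicity of kneading sequences, which allows a sequence to persist on an interval of parameters. For $x^2+c$ it goes back to~\cite{MT}; see also~\cite{Ts}. Levin, Shen and van Strien~\cite{LSS} proved it for certain flat families, and partially for large real $\ell$. They point out that no real method had succeeded for any exponent. A recent preprint of Benedicks and Rodrigues~\cite{BR} addresses monotonicity for all $\ell>1$ through Teichm\"uller theory. We use none of these results.

\paragraph{Contribution of this paper.}
We prove rigidity and density of hyperbolicity for all real exponents and for a large class of flat critical points, with no restriction on combinatorics. For $\ell=2$ this gives a proof of the theorem of~\cite{GS},~\cite{Ly} without complex analysis.

We treat only the parameter side of universality. Convergence of renormalization for every real $\ell$ is not proved here.

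\subsection{Statement of main results.}
\begin{defi}
A continuous function $\varphi:[0,a]\to[0,2a]$ with $\varphi(0)=0$ and $\varphi(a)=2a$ is {\em admissible} if it is real-analytic on $(0,a]$, has $\varphi'>0$ there, and
\[ g(x):=\frac{x\varphi''(x)}{\varphi'(x)} \]
is positive and non-increasing.
\end{defi}

The function $x^\ell$ is admissible for every $\ell>1$, with $g=\ell-1$. The flat functions $A\exp(-x^{-s})$, $s>0$, and $A\exp(-e^{1/x})$ are admissible once $A$ is large enough. The choice $s=2$ gives, in an affine coordinate, maps of the form that appears in~\cite{LS}.

Fix an admissible $\varphi$ and put
\[ f_c(x)=\varphi(|x|)+c,\qquad -a\le c\le 0 .\]
This map has one positive fixed point $b=b(c)$. It is repelling, $b(0)\le b\le a$, and $f_c$ maps $[-b,b]$ into itself. The {\em kneading sequence} of $f_c$ is $(\sgn f_c^j(0))_{j\ge1}$.

\begin{theo}\label{t1}
Suppose that $f_{c'}$ and $f_{c''}$ have the same kneading sequence and that all their cycles are repelling. Then $c'=c''$. In particular, a non-periodic kneading sequence occurs for at most one parameter.
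\end{theo}

The family is full (see~\cite{CE}). Hence it contains exactly one infinitely renormalizable map of each combinatorial type, bounded or not.

\begin{theo}\label{t2}
The parameters $c$ for which $f_c$ has a hyperbolic attracting cycle form an open and dense subset of $[-a,0]$.
\end{theo}

Both theorems come from a lower bound on the speed of preimages of the critical point. For $x\in(0,b]$, let $q(x)$ be the least $j\ge1$ with $|f_c^j(x)|<x$, and put $q(x)=\infty$ if there is none. We call $\zeta\in(0,b)$ a {\em closest precritical point} of order $p$ if $q(\zeta)=p$ and $f_c^p(\zeta)=0$. Such a point moves smoothly with $c$.

\begin{theo}\label{t3}
For every $c$ and every closest precritical point $\zeta$ of $f_c$,
\[ -\frac{d\log\zeta}{dc}\ \ge\ \frac{g(a)}{2a\varphi'(a)}\int_\zeta^b q(x)\,\frac{dx}{x}\; .\]
\end{theo}

\subsection{Plan of the proof.}
Let $y_j=f_c^j(\zeta)$. Up to a positive factor, the speed of $\zeta$ equals the signed sum $\sum_j 1/Df_c^{j-1}(y_1)$. We order its terms by the position of $y_j$ and show that all partial sums are positive.

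Rescaling the interval $(-r,r)$ yields an identity which expresses the partial sum up to $f_c(r)$ through the preceding ones. Its kernel is governed by the nonlinearity of first return branches to $(-r,r)$. Section~\ref{s3} bounds this nonlinearity. The kernel turns out to be non-negative except near orientation-reversing cycles, and there its negative part is paid for by the returns that follow. Section~\ref{s4} proves Theorem~\ref{t3}. Section~\ref{s5} integrates it over the parameter.

The signed sum is the transversality sum of~\cite{Ts}. Step functions with these jumps are familiar as the saltus part of invariant densities of piecewise expanding maps, see~\cite{BS}. A cone of monotone perturbations was used for period doubling in~\cite{EE}. Nice points were introduced in~\cite{Ma2}.

\paragraph{Standard tools.}
Write $N(x)=g(x)/x$. Then $-S\varphi=N^2/2-N'>-N'>0$, so $f=f_c$ has negative Schwarzian derivative. Also, $\varphi'(x)\le\varphi'(a)(x/a)^{g(a)}$. Put $I_r=(-r,r)$. We use the following facts, see~\cite{dMvS}.
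\begin{itemize}
\item[(F1)] If $SH\ge0$, then $n=H''/H'$ satisfies $n'=n^2/2+SH$. So $n$ is non-decreasing, and $n(t_0)\le k$ with $k>0$ implies $n(t)\le(1/k+(t_0-t)/2)^{-1}$ for $t\le t_0$. Moreover, $|H'|\ge|M'|$ for every M\"obius map $M$ osculating $H$. Finally, $|Df^j|$ has no positive local minimum.
\item[(F2)] (Singer) A non-repelling cycle attracts all points between $0$ and some point of the cycle. The kneading sequence is then periodic.
\item[(F3)] (Ma\~n\'e) If all cycles which avoid $I_r$ are repelling, then the points whose orbits avoid $I_r$ form a set of measure zero.
\end{itemize}

\section{Gaps and inverse branches}\label{s2}
Until Section~\ref{s5} we fix $f=f_c$ and a closest precritical point $\zeta$ of order $p$.

A point $r\in(0,b]$ is {\em nice} if $q(r)=\infty$. In that case every component of $f^{-j}(I_r)$ is either contained in $I_r$ or disjoint from it. A {\em gap} is a component of the set of points of $(0,b)$ which are not nice. Let $(\alpha_1,\beta_1)$ be the gap containing $\zeta$. The {\em radius} of a cycle is the least modulus of its points.

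A {\em branch} $H$ of length $n\ge0$ is a local inverse of $f^n$. Its {\em passes} at $x$ are the points $f^k(H(x))$, $0\le k<n$. Its {\em outward nonlinearity} is
\[ \nu_H(x)=\sgn(x)\,H''(x)/H'(x) .\]
By (F1), $\nu_H(x)$ does not decrease as $x$ moves away from $0$.

\begin{lem}\label{gap}
We have $\alpha_1>0$, and all cycles of radius greater than $\alpha_1$ are repelling. Let $(\alpha,\beta)$ be a gap with $\alpha\ge\alpha_1$. Then:
\begin{enumerate}
\item $q$ is constant on the gap. For a suitable sign $\sigma$, the map $R=\sigma f^q$ is decreasing on $[\alpha,\beta]$, with $R(\alpha)=\alpha$ and $R(\beta)=-\beta$.
\item If the cycle of radius $\alpha$ is repelling, then $|R'|>1$ on $[\alpha,\beta]$.
\item The branch $h$ of length $q-1$ with $h(\sigma R(x))=f(x)$ extends to $[-\beta,\beta]$, and its passes there have modulus at least $\beta$.
\end{enumerate}
\end{lem}
\begin{proof}
If $r$ is not nice, then $|f^j(r)|>r$ for $0<j<q(r)$, since equality would make $r$ nice. Hence the finite level sets of $q$ are open, and $q$ is constant on each gap. It follows that $f^q$ is monotone on the gap and that $|f^q(x)|=x$ at both endpoints.

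On the gap of $\zeta$ the map $f^q$ has a zero. So $\alpha_1>0$, and $f^q$ has opposite signs at the endpoints. A non-repelling cycle of radius greater than $\alpha_1$ would attract $\alpha_1$ by (F2), which is impossible because $\alpha_1$ lands on a cycle of radius $\alpha_1$.

If $f^q$ had equal signs at the endpoints of a gap, then $|f^q|$ would be increasing with slope at most $1$ at $\alpha$. This cannot happen when the cycle of radius $\alpha$ is repelling. We have proved the first claim, and the second follows from (F1).

Now pull $I_\beta$ back along the orbit of the gap. Suppose that the interval at time $j$, $0<j<q$, lies in $I_\beta$. Then $x<|f^j(x)|<\beta$ on the gap, so the cycle of radius $\beta$ is not repelling, a contradiction. Thus all these intervals are disjoint from $I_\beta$, which gives the third claim.
\end{proof}

We call $h$ the {\em branch of the gap}. A point $\alpha>\alpha_1$ is a {\em flip point} if it is the radius of a cycle with negative multiplier.

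Flip points are exactly the left endpoints $\alpha>\alpha_1$ of gaps. Indeed, if the cycle has minimal period $q$ and negative multiplier, then points slightly to the right of $\alpha$ have return time $q$. Conversely, $R'(\alpha)$ is a power of the multiplier, and it is negative.

Points slightly to the left of a flip point $\alpha$ have return time $2q$. So $\alpha$ is also the right endpoint of a gap $(\alpha^-,\alpha)$, where $\alpha^-\ge\alpha_1$. Applying Lemma~\ref{gap} to this gap, we see that $R$ extends monotonically to $[\alpha^-,\beta]$ and that $R^2(\alpha^-)=-\alpha^-$. Put $Q=R^{-1}$. Then $f\circ Q(t)=h(\sigma t)$, and the branch of the gap $(\alpha^-,\alpha)$ is
\begin{equation}\label{inner}
\sigma t\mapsto h(\sigma Q(t)) .
\end{equation}

\paragraph{Ties.}
Suppose that $H$ has positive length and that all its passes at $x\ne0$ have modulus at least $|x|$. Move $x$ away from $0$ until, for the first time, some pass has the same modulus as $x$. This happens before any pass reaches $0$, and no later than $|x|=b$. The resulting value $\xi$ of $|x|$ is the {\em tie} of $(H,x)$. At the tie, the orbit from the last pass of modulus $\xi$ to $x$ goes once around a cycle of radius $\xi$. In particular, $\xi$ is nice.

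\section{Real bounds}\label{s3}
\subsection{An elementary inequality}
Given $g>0$ and $k_*\ge g$, define for $0\le t\le1$
\[ D(t)=\frac{2t}{1+2/k_*-t}-g,\qquad E(t)=g-\frac{2t}{1+2/g-t}\; .\]
The function $D$ is increasing and convex, with $D(1)=k_*-g$. The function $E$ is decreasing and concave, with $E(1)=0$.

\begin{lem}\label{alg}
Let $g>0$, $0<z<1$, $\beta>1$ and $m\in\mathbb R$ satisfy
\begin{equation}\label{hyp}
2m-gz\le\frac{2}{(1+2/g)\beta-1},\qquad (\beta-1)\bigl(1+m(1+\beta)\bigr)\ge z(1+\beta).
\end{equation}
Then there is $k_*\in[g,2g+2]$ such that
\begin{equation}\label{i}
2m+\frac{zg}{1+g}\le k_* .
\end{equation}
Either $k_*=g$, or $m>0$ and both
\begin{equation}\label{ii}
2m+z\left(\frac{k_*}{1+k_*}-\frac{2gz^2}{(1+k_*)^2(1+2m+2z)}\right)\le k_*
\end{equation}
and
\begin{equation}\label{iii}
D(1-u)\le0,\qquad \theta D(1)\le E(1-u)
\end{equation}
hold, where
\[ \mu=m(1-z),\qquad u=\frac{2z^2}{1+z^2+2\mu},\qquad \theta=1-\frac{z^2}{1+\mu u}\;.\]
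\end{lem}
\begin{proof}
Write $\ell=1+g$. If $2m+zg/\ell\le g$, take $k_*=g$. Otherwise $m>0$, and the increasing function
\[ \psi(x)=x-2m-\frac{zx}{1+x},\qquad x\ge0,\]
has a zero $k>g$. Put $K=1+k$ and $d=k-g$, so that $2m=k(K-z)/K$.

The second inequality of~(\ref{hyp}) is an equality at $\beta=(K+z)/(K-z)$, and it fails for smaller $\beta$. So the first one gives
\[ \frac{k(K-z)}{K}-gz\le\frac{g(K-z)}{K+\ell z}\;.\]
After multiplying out, this reads
\begin{equation}\label{d}
d\,(K^2-z^2)\le g(g+2)z^2K .
\end{equation}
In particular $d\le g+2$. Since $2\mu\le k(1-z^2)$ and $\ell\le K$, we also have
\begin{equation}\label{mu}
1+\ell z^2+2\mu\le K+z^2 .
\end{equation}
Now set
\[ \varepsilon=K-\frac{K^2-1}{2(1-z)}\le1,\qquad \eta=\frac{z^2\max(\varepsilon,0)}{K(K+z^2)},\qquad k_*=k-\eta d .\]

{\em Proof of~(\ref{iii}).} Since $k_*\le k$, the inequality $D(1-u)\le0$ follows from $2d\le uk(g+2)$. By~(\ref{mu}), it is enough to know that $d(K+z^2)\le z^2k(g+2)$. This holds because, by~(\ref{d}),
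\[ d(K+z^2)\le z^2\bigl(g(g+2)+2d\bigr)\le z^2k(g+2).\]
Next, (\ref{d}) and~(\ref{mu}) give
\[ E(1-u)=\frac{g(g+2)z^2}{1+\ell z^2+2\mu}\ge\frac{d\,(K^2-z^2)}{K(K+z^2)}\;.\]
Using $\mu u\le k(1-z)/2$ and $\theta\ge(1-z^2)/(1+\mu u)$, we get
\begin{align*}
\theta K(K+z^2)-(K^2-z^2)&=z^2\,\frac{(K+1)(1+\mu u)-K(K+z^2)}{1+\mu u}\\
&\le\frac{z^2(1-z^2)\varepsilon}{1+\mu u}\le\theta z^2\max(\varepsilon,0).
\end{align*}
Hence $\theta D(1)=\theta(1-\eta)d\le E(1-u)$.

{\em Proof of~(\ref{i}).} We have $k-(2m+zg/\ell)=zd/(K\ell)\ge\eta d$.

{\em Proof of~(\ref{ii}).} If $\varepsilon\le0$, then $k_*=k$ and the claim is clear. Let $\varepsilon>0$. Then $\psi(k_*)\ge-\eta d\,(1-z/K^2)$. Since $1+k_*\le K$ and $1+2m\le K$, it suffices to show that
\[ \eta d\left(1-\frac{z}{K^2}\right)\le\frac{2gz^3}{K^2(K+2z)}\;.\]
By~(\ref{d}), this follows from $\Phi\le1$, where
\[ \Phi=z\,\varepsilon\cdot\frac{g+2}{2}\cdot\frac{K+2z}{K+z^2}\cdot\frac{K^2-z}{K^2-z^2}\;.\]
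Put $v=(K^2-1)/(1-z)$ and $w=zv$. Then
\[ \varepsilon=1-\frac{k^2}{2}-\frac w2\le\Bigl(1-\frac{k^2}2\Bigr)\Bigl(1-\frac w2\Bigr),\]
and both factors on the right are positive. Moreover,
\[ \frac{K+2z}{K+z^2}\le\frac{1+2z}{1+z^2},\qquad \frac{K^2-z}{K^2-z^2}=\frac{1+v}{1+z+v}\le\frac1{1+z}\cdot\frac{1+2w}{1+w}\;.\]
Therefore
\[ \Phi\le\frac{z(1+2z)}{(1+z)(1+z^2)}\cdot\Bigl(1+\frac k2\Bigr)\Bigl(1-\frac{k^2}2\Bigr)\cdot\Bigl(1-\frac w2\Bigr)\frac{1+2w}{1+w}\;.\]
The first factor is at most $4/5$, since $4z^3-6z^2-z+4$ decreases on $[0,1]$ to the value $1$. The second is at most $1+k/2-k^2/2\le9/8$. The third equals $1+(w/2-w^2)/(1+w)\le17/16$. The product of these bounds is less than $1$.
\end{proof}

\subsection{Nonlinearity of branches}
Let $\alpha$ be a flip point, with its gap $(\alpha,\beta)$ and the associated $\sigma,R,Q,h$. When working near $\alpha$ we rescale so that $\alpha=1$, and we put
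\[ g=g(\alpha),\qquad z=-Q'(1)\in(0,1),\qquad 2m=Q''(1)/Q'(1).\]
From $f\circ Q(t)=h(\sigma t)$ we get $\nu_h(\sigma)=2m-gz$. The M\"obius map osculating $Q$ at $1$ is
\[ M(t)=1-\frac{z(t-1)}{1-m(t-1)}\;.\]
By (F1), $Q\ge M$ to the left of $1$ and $Q\le M$ to the right of $1$.

\begin{prop}\label{bound}
Let $(H,x)$ have a tie $\xi>\alpha_1$.
\begin{enumerate}
\item[(a)] If $\xi$ is not a flip point, then $\nu_H\le N(\xi)$ at the tie.
\item[(b)] If $\xi=\alpha$ is a flip point, then its data satisfy~(\ref{hyp}). In the rescaled coordinate, $\nu_H\le k_*$ at the tie, with $k_*$ from Lemma~\ref{alg}.
\end{enumerate}
\end{prop}

\paragraph{Consequences.}
We record two consequences first, because they are used for shorter branches in the proof. Denote by $D_\alpha,E_\alpha$ the functions $D,E$ formed from the data of $\alpha$. In case (b), (F1) gives
\begin{equation}\label{def}
|x|\,\nu_H(x)\le g(\alpha)+D_\alpha(|x|/\alpha).
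\end{equation}
We claim that the last term is non-positive for $|x|\le\alpha^-$. This is clear if $k_*=g$. Otherwise $m>0$, and comparison with $M$ gives, in the rescaled coordinate,
\begin{equation}\label{Q2}
1-Q^2(t)\ge\frac{z^2(1-t)}{1+\mu(1-t)}\qquad(-\alpha^-\le t\le1).
\end{equation}
At $t=-\alpha^-$ we have $Q^2(t)=\alpha^-$, so $(1-\alpha^-)(1+2\mu)\ge z^2(1+\alpha^-)$. That is,
\begin{equation}\label{u}
\alpha^-\le1-u ,
\end{equation}
and the claim follows from~(\ref{iii}).

There are no nice points between $\xi^-$ and a flip point $\xi$, and both $g$ and $N$ are non-increasing. Hence the Proposition implies:
\begin{itemize}
\item[(C)] If $r>\alpha_1$ is nice, $|x|=r$, and all passes of $H$ at $x$ have modulus at least $r$, then $\nu_H(x)\le N(r)$, unless $r$ is a flip point and is the tie of $(H,x)$.
\end{itemize}
Statement (C) is trivial for branches of length $0$.

\paragraph{Proof of Proposition~\ref{bound}.}
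We use induction on the length of $H$.

(a) Split $H$ at its last pass of modulus $\xi$. Let $H_1$ be the branch formed by the steps before this pass, and $H_2$ the branch formed by the steps after it. Let $\lambda>1$ be the multiplier of the cycle. By the chain rule, at the tie
\[ \nu_H=\nu_{H_2}-\lambda^{-1}\bigl(N(\xi)-\nu_{H_1}\bigr).\]
By (C), both $\nu_{H_1}$ and $\nu_{H_2}$ are at most $N(\xi)$. The claim follows.

(b) The branch $h$ is shorter than $H$. The periodic point of modulus $\beta$ is $-\sigma\beta$, so $\sigma\beta$ is not periodic and $\beta$ is not the tie of $(h,\sigma\beta)$. By (C), $\nu_h(\sigma\beta)\le N(\beta)\le g/\beta$. Now (F1) gives the first inequality of~(\ref{hyp}). The second one says that $\beta=Q(-\beta)\ge M(-\beta)$. In particular, $2m-gz\le g$.

At the tie $x=\sigma$, and $H(\sigma t)=H_1(\sigma_1Q(t))$ for a shorter branch $H_1$ and a sign $\sigma_1$. Thus
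\begin{equation}\label{rec}
\nu_H(\sigma)=2m-z\,\nu_{H_1}(\sigma_1).
\end{equation}

Suppose first that all passes of $H_1$ at $\sigma_1$ have modulus greater than $1$. Since $1$ is nice, $H_1$ extends to $[-1,1]$ with passes of modulus at least $1$. Let $n(t)$ be the nonlinearity of $t\mapsto H_1(-\sigma_1t)$. Then $n(1)=\nu_{H_1}(-\sigma_1)$ and $n(-1)=-\nu_{H_1}(\sigma_1)$, so we need an upper bound for $n(-1)$.

If $n(1)\le g$, then $n(-1)\le g/(1+g)$ by (F1), and~(\ref{i}) finishes the proof. If $n(1)>g$, then by (C) the tie of $(H_1,-\sigma_1)$ is $1$. By induction, $g<n(1)\le k_*$. Moreover, $t\mapsto H_1(-\sigma_1t)$ factors through $Q$ on $[-1,1]$. Its Schwarzian derivative $\Sigma$ therefore satisfies $\Sigma\ge|S\varphi|(Q)\,Q'^2$.

Put $\tau(t)=1+k_*(1-t)/2$ and $\delta=k_*/\tau-n$. Then $\delta\ge0$ on $[-1,1]$, and the equation in (F1) gives $(\tau^2\delta)'\le-\tau^2\Sigma$. Since $k_*\ge2m>0$, we have $\tau^2|Q'|\ge\tau^2|M'|\ge z$ on $[-1,1]$. Hence
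\begin{align*}
(1+k_*)^2\delta(-1)&\ge z\int_1^{Q(-1)}|S\varphi|\ \ge\ z\bigl(N(1)-N(Q(-1))\bigr)\\
&\ge zg\Bigl(1-\frac1{M(-1)}\Bigr)=\frac{2gz^2}{1+2m+2z}\;.
\end{align*}
Now~(\ref{rec}) and~(\ref{ii}) give $\nu_H(\sigma)\le k_*$.

In general, we repeat the splitting until we reach a branch with no pass of modulus $1$. Its outward nonlinearity $a_0$ is at most $g$ by (C), and we have just shown that $2m-za_0\le k_*$. The number $\nu_H(\sigma)$ is an iterate of $a_0$ under $a\mapsto2m-za$. This map is a decreasing contraction, so every iterate is at most $\max(a_0,2m-za_0)\le k_*$. The Proposition is proved.

\begin{coro}\label{gb}
The branch $h$ of any gap $(\alpha,\beta)$ with $\alpha\ge\alpha_1$ satisfies $\nu_h\le N(\beta)$ on $[-\beta,\beta]\setminus\{0\}$.
\end{coro}
\begin{proof}
This follows from (C), except on the side of the periodic point when $\beta$ is a flip point. In that case $h$ has the form~(\ref{inner}). In terms of the data of $\beta$, its outward nonlinearity at the periodic point is $2m-z(2m-gz)$. This equals $(1-z)(2m-gz)+zg\le g$.
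\end{proof}

\subsection{Sums along returns}
The next lemma shows that the excess in~(\ref{def}) is covered by the subsequent returns.

\begin{lem}\label{pay}
Let $\alpha$ be a flip point and $t_0\in(\alpha^-,\alpha)$. Put $t_j=R^{2j}(t_0)$ for $j\le J$, where $J$ is the first index with $|t_J|\le\alpha^-$. Then
\[ D_\alpha(t_0/\alpha)\le\sum_{j=1}^JE_\alpha(|t_j|/\alpha).\]
\end{lem}
\begin{proof}
Rescale so that $\alpha=1$. By~(\ref{iii}) we may assume that $k_*>g$ and $t_0>t_*:=1-u$. By~(\ref{u}) there is a first $i\le J$ with $t_i\le t_*$, and then $|t_i|\le t_*$.

For $t\in[t_*,1]$, inequality~(\ref{Q2}) gives $Q^2(t)-t\le\theta(1-t)$, while concavity gives $E(t)\ge(1-t)E(t_*)/u$. With $C=E(t_*)/(\theta u)$ we obtain
\[ E(t_j)\ge C(t_{j-1}-t_j)\quad(0<j<i),\qquad E(|t_i|)\ge E(t_*)\ge C(t_{i-1}-t_*).\]
So the sum is at least $C(t_0-t_*)$. By~(\ref{iii}) and the convexity of $D$,
\[ C(t_0-t_*)\ge(t_0-t_*)D(1)/u\ge D(t_0). \]
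\end{proof}

Let $r$ lie in a gap $(\alpha,\beta)$ with $\alpha\ge\beta_1$. Suppose that $x\in(0,r)$ returns to $I_r$, and that its first return is $x'$. Let $H$ be the branch with $H(x')=f(x)$ along this orbit. Define
\begin{equation}\label{kernel}
\kappa_r(x)=g(x)-x'H''(x')/H'(x') .
\end{equation}

\begin{prop}\label{block}
Apart from countably many $x$, the following statements hold.
\begin{enumerate}
\item[(a)] If $x\in(\alpha^-,r)$, then $\kappa_r(x)\ge0$.
\item[(b)] If $x=x_0<\alpha^-$, then $\kappa_r(x)\ge-g(\alpha)-2$. Let $x_1,x_2,\dots$ be the moduli of the successive returns of $x_0$ to $I_r$, and let $J\ge1$ be the first index with $x_J\le\alpha^-$. Then $\sum_{j=0}^{J-1}\kappa_r(x_j)\ge0$.
\end{enumerate}
\end{prop}
\begin{proof}
(a) Here $H$ is the branch of $(\alpha,\beta)$ or the branch of $(\alpha^-,\alpha)$. The second case occurs only for $x<\alpha$. Apply Corollary~\ref{gb}.

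(b) We may assume that $H$ has positive length and $x'\neq 0$. The tie $\xi$ of $(H,x')$ is at least $\alpha$. Otherwise some pass would cross $\pm\alpha$ while $x'$ stays in $I_\alpha$, although $\alpha$ is nice. So $g(\xi)\le g(x_0)$.

If $\xi$ is not a flip point, or if $x_1\le\xi^-$, then $\kappa_r(x_0)\ge0$ by Proposition~\ref{bound} and~(\ref{def}), and we conclude by (a). In the remaining case $\xi^-<x_1<r$. As $\beta$ is nice, this forces $\xi=\alpha$ or $\xi=\beta$. By~(\ref{def}),
\[ \kappa_r(x_0)\ge-D_\xi(x_1/\xi)\ge-g(\alpha)-2 .\]

Follow the sequence $t_j$ of Lemma~\ref{pay} for the flip point $\xi$, starting from $t_0=x_1$. By that lemma and (a), it suffices to show that the passage from $t_{j-1}$ to $t_j$ contributes at least $E_\xi(|t_j|/\xi)$ to the sum.

If this passage is a single return to $I_r$, its branch is that of the gap $(\xi^-,\xi)$. The bound then follows from Corollary~\ref{gb} and (F1).

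Otherwise $\xi=\alpha$ and $s=R(t_{j-1})<r$. The passage consists of two returns, both with the branch $h$ of $(\alpha,\beta)$. They contribute
\[ \bigl(g(s)-s\,\nu_h(\sigma s)\bigr)+\bigl(g(t_{j-1})-|t_j|\,\nu_h(\sigma t_j)\bigr).\]
By Corollary~\ref{gb} and (F1), the first bracket is non-negative and the second is at least $E_\alpha(|t_j|/\alpha)$.
\end{proof}

\section{Positivity}\label{s4}
For $1\le j\le p$ put $y_j=f^j(\zeta)$ and $w_j=1/Df^{j-1}(y_1)$. Then $y_p=0$, and $y_1$ is the leftmost of these points. Define
\[ \rho(y)=\sum_{j:\ y_j<y}w_j,\qquad W(f(x))=xf'(x),\qquad \rho_0(y)=\frac{W(y_1)}{2W(y)}\;.\]
Note that $W'(f(x))=1+g(|x|)$ and
\begin{equation}\label{tel}
w_{j+1}W(y_{j+1})=w_jy_j\qquad(j<p).
\end{equation}
For $y\in(y_1,b)$ let
\[ P\rho(y)=\sum\frac{\rho(t)}{|Df^n(t)|}\;.\]
The sum runs over all $n\ge1$ and $t\in(y_1,y)$ such that $f^n(t)=y$ and $f^j(t)>y$ for $0<j<n$.

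\begin{prop}\label{pos}
On $(y_1,b)$ we have $\rho>0$, and $\rho\ge\rho_0+P\rho$ almost everywhere.
\end{prop}

The proof occupies the next three paragraphs.

\paragraph{Transport.}
\begin{lem}\label{tr}
Suppose that $\rho>0$ and $\rho\ge\chi+P\rho$ almost everywhere on $(y_1,Y)$, where $\chi\ge0$. Then the following hold for almost every $y\in(y_1,Y)$.
\begin{enumerate}
\item[(a)] $\rho(y)\ge\sum\chi(t)/|Df^n(t)|$, summed over $n\ge0$ and $t>y_1$ with $f^n(t)=y$ and $f^j(t)>t$ for $0<j\le n$.
\item[(b)] If $Y_0<y$, then $\rho(y)\ge\sum\rho(t)/|Df^n(t)|$, summed over $n\ge1$ and $t\in(y_1,Y_0]$ with $f^n(t)=y$ and $f^j(t)>Y_0$ for $0<j\le n$.
\end{enumerate}
\end{lem}
\begin{proof}
Take an orbit segment from $t$ to $y$ which stays to the right of $t$. Cut it at its leftmost point after $t$, then at the leftmost point of the remainder, and so on. This writes it uniquely as a chain of segments of the kind counted by $P$. The endpoints of the chain increase to $y$.

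To obtain (a), substitute the assumed inequality into itself repeatedly. To obtain (b), do the same with $\rho\ge P\rho$, but substitute only at points to the right of $Y_0$.
\end{proof}

\paragraph{The rescaling identity.}
Call $r\in(\beta_1,b)$ {\em generic} if it lies in a gap and differs from all $|y_j|$. By (F3), almost every $r$ is generic. Fix such an $r$, with its gap $(\alpha,\beta)$ and the associated $q,R$. Put $L=(c,f(r))$, and take an integer $T\ge\max(p,2q)$.

If $y\in L$ first enters $I_r$ at a time $n$ with $0\le n\le T$, put $V(y)=f^n(y)/Df^n(y)$. For other $y\in L$ put $V(y)=0$. Let $\Theta=W-V$.

Every $y_i\in I_r$ is the first entry of exactly one $y_j\in L$, and then $w_jV(y_j)=w_iy_i$. Also, $y_j\in L$ if and only if $j=1$ or $y_{j-1}\in I_r$. Together with~(\ref{tel}) and $y_p=0$, this gives
\begin{equation}\label{id0}
\sum_{y_j\in L}w_j\Theta(y_j)=W(y_1).
\end{equation}

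The function $\Theta$ is piecewise smooth, with finitely many jumps, none of them at the points $y_j$. For $0<x<r$ we have $\Theta'(f(x))=\kappa_r(x)$ if $f(x)$ enters $I_r$ by time $T$, and $\Theta'(f(x))=1+g(x)$ otherwise. The limit of $\Theta$ at the right end of $L$ is
\[ \omega=f'(r)\Bigl(r-\frac{R(r)}{R'(r)}\Bigr).\]
Since $|R(r)|<r$ and $|R'(r)|>1$, we have $0<\omega<2W(f(r))$.

A jump occurs at $t$ when the orbit of $t$ first meets $[-r,r]$ at an endpoint, at a time $n-1\le T$. On one side of $t$ the entry takes place at that time. On the other side it takes place $q$ steps later. If $n-1+q\le T$, the jump of $\Theta$ in the direction of increasing $y$ is therefore
\[ \frac{r-R(r)/R'(r)}{|Df^{n-1}(t)|}=\frac{\omega}{|Df^n(t)|}\;.\]
If $n-1+q>T$, it is $r/|Df^{n-1}(t)|$, which is also positive. As $T\to\infty$, the pairs $(t,n)$ with $t>y_1$ exhaust those that define $P\rho(f(r))$.

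Summing~(\ref{id0}) by parts, we obtain
\begin{equation}\label{id}
\omega\,\rho(f(r))=W(y_1)+A+\sum_t\rho(t)\cdot(\mbox{jump of }\Theta\mbox{ at }t),
\end{equation}
where $A=\int_{y_1}^{f(r)}\rho\,\Theta'\,dy$.

\paragraph{Proof of Proposition~\ref{pos}.}
By Lemma~\ref{gap}, $|y_j|\ge\beta_1$ for $j<p$, and on $(y_1,f(\beta_1))$ we have $\rho=1\ge\rho_0$ and $P\rho=0$. Let $r_*\in[\beta_1,b]$ be maximal with the property that $\rho>0$ on $(y_1,f(r_*))$ and $\rho\ge P\rho$ almost everywhere on this interval.

Let $r<r_*$ be generic, and put $Y_0=f(\alpha^-)$. By Proposition~\ref{block}(a), $\Theta'\ge0$ to the right of $Y_0$. If $Y_0\le y_1$, this shows that $A\ge0$. Otherwise, apply Lemma~\ref{tr}(b) to the right of $Y_0$ and change variables. This gives
\begin{equation}\label{A}
A\ge\int_{y_1}^{Y_0}\rho(t)\Bigl(\Theta'(t)+\sum_{j=1}^{J-1}\kappa_r(x_j)\Bigr)dt\ \ge\ 0 ,
\end{equation}
where $t=f(x_0)$ and the notation is that of Proposition~\ref{block}(b). If $t$ does not enter $I_r$ by time $T$, we keep only the positive term $\Theta'(t)$. Letting $T\to\infty$ in~(\ref{id}), we get $\rho\ge\rho_0+P\rho$ at $f(r)$.

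It remains to show that $r_*=b$. Suppose not. Let $r>r_*$ be generic and close to $r_*$, and put $X=(f(r_*),f(r))$. Then $\rho$ is constant on $X$. There are two cases.
\begin{itemize}
\item If $r_*\ne|y_j|$ for all $j<p$, then $\rho$ has no jump at $f(r_*)$, so $\rho>0$ on $X$.
\item If $r_*=|y_j|$ for some $j<p$, then $r_*$ is not nice and lies inside a gap. So $\Theta$ is smooth on $X$, with derivative bounded independently of $r$.
\end{itemize}
In both cases, all jump terms in~(\ref{id}) are non-negative. Since $\Theta'\ge-g(\zeta)-2$ and $\rho$ is bounded, the integral of $\rho\Theta'$ over $X$ is at least $-o(1)$ as $r\downarrow r_*$.

Let $B_r$ be the set of points whose orbit visits $X$ before it comes to $[c,y_1]$. As $r\downarrow r_*$, these sets decrease to a set of points whose orbits avoid $I_\zeta$. By (F3), $|B_r|\to0$.

We repeat the estimate~(\ref{A}), using Lemma~\ref{tr}(b) with $Y=f(r_*)$, for those $t$ which are not in $B_r$. For $t\in B_r$ we use only $\Theta'\ge-g(\zeta)-2$. The result is $A\ge-o(1)$, uniformly in $T$.

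Hence, for all generic $r>r_*$ close to $r_*$, identity~(\ref{id}) gives
\[ \omega\rho(f(r))\ge W(y_1)/2+\omega P\rho(f(r))>0 .\]
This contradicts the maximality of $r_*$, and the Proposition is proved.

\paragraph{Proof of Theorem~\ref{t3}.}
Let $S=\sum_{j=1}^pw_j$. Differentiating $f_c^p(\zeta)=0$, we find $d\zeta/dc=-S/f'(\zeta)$. That is,
\[ -\frac{d\log\zeta}{dc}=\frac{S}{W(y_1)}\;.\]
By~(\ref{tel}), $\sum_{j=1}^pw_j(W(y_j)-y_j)=W(y_1)$. Summing by parts,
\[ S\,(W(b)-b)=W(y_1)+\int_{y_1}^b\rho\,(W'-1)\,dy\ \ge\ g(a)\int_{y_1}^b\rho\,dy .\]
Here $0<W(b)-b<a\varphi'(a)$.

For almost every $t=f(x)$, $x>\zeta$, there are exactly $q(x)$ integers $n\ge0$ such that $f^j(t)>t$ for $0<j\le n$. Integrating Lemma~\ref{tr}(a) with $\chi=\rho_0$ therefore gives
\[ \int_{y_1}^b\rho\,dy\ \ge\ \int_\zeta^b\rho_0(f(x))\,q(x)f'(x)\,dx=\frac{W(y_1)}2\int_\zeta^bq(x)\,\frac{dx}x\;.\]
Theorem~\ref{t3} follows.

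\section{Rigidity}\label{s5}
\subsection{Proof of Theorem~\ref{t1}}
Put $\Lambda=\varphi'(a)>1$ and $\gamma=g(a)/\log\Lambda$. Suppose that $x$ lies in a gap on which $|R'|>1$. Then
\[ 1<f'(x)\Lambda^{q(x)-1}\le(x/a)^{g(a)}\Lambda^{q(x)} ,\]
so that
\begin{equation}\label{q}
q(x)\ge\gamma\log(a/x).
\end{equation}

If all cycles of $f$ are repelling, the proof of Lemma~\ref{gap} applies to every gap. Each gap then has a positive left endpoint and contains a preimage of $0$. By (F3), almost every point lies in a gap. So preimages of $0$ accumulate at $0$.

Now suppose that $c'<c''$ satisfy the hypothesis of Theorem~\ref{t1}. Let $\zeta_n$ be the smallest positive point which $f_{c''}$ maps to $0$ in at most $n$ steps. It is a closest precritical point. Its order $p_n$ tends to infinity, and $\zeta_n\to0$.

Continue $\zeta_n$ as $c$ decreases from $c''$. By Theorem~\ref{t3} it increases, so it cannot reach $0$. It cannot reach the fixed point $b$ either. An equality $|f_c^j(\zeta_n)|=\zeta_n$ with $0<j<p_n$ is impossible for a point that lands on $0$ at time $p_n$. Hence $\zeta_n(c)$ is a closest precritical point with a constant itinerary for all $c\in[c',c'']$.

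At $c''$, the points $f^j(\zeta_n)$ and $f^j(0)$ have the same sign for $0<j<p_n$. The kneading sequences agree, so this is also true at $c'$. Thus $(0,\zeta_n(c'))$ contains no preimage of $0$ of order less than $p_n$, and we conclude that $\zeta_n(c')\to0$.

For every $c\in[c',c'']$, inequality~(\ref{q}) holds for almost all $x>\zeta_n(c)$. Outside the gap of $\zeta_n(c)$ this follows from Lemma~\ref{gap}. Inside that gap we have
\[ q(x)=p_n\ge\gamma\log\bigl(a/\zeta_n(c'')\bigr)\ge\gamma\log(a/x).\]

Put $\lambda_n(c)=\log(b(0)/\zeta_n(c))$. For large $n$ it is positive on $[c',c'']$. Theorem~\ref{t3} and~(\ref{q}) give
\[ \frac{d\lambda_n}{dc}\ge C\lambda_n^2,\qquad C=\frac{\gamma\,g(a)}{4a\Lambda}\;.\]
Integrating, we get $1/\lambda_n(c')\ge C(c''-c')$. The left-hand side tends to $0$, a contradiction. The last statement of the Theorem follows from (F2).

\subsection{Proof of Theorem~\ref{t2}}
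Analyticity of $\varphi$ is needed only in the following lemma.

\begin{lem}\label{neu}
Only countably many maps $f_c$ have a neutral cycle.
\end{lem}
\begin{proof}
Fix $k$ and let
\[ Z=\{(c,x):\ f_c^k(x)=x,\ Df_c^k(x)=1\} .\]
The corresponding orbits stay away from $0$, so $Z$ is a compact real-analytic set. Its projection $\Gamma$ to the parameter axis is a finite union of points and closed intervals, and $0\notin\Gamma$.

Suppose that $\Gamma$ has a non-degenerate component, with right endpoint $c_*$. Then $Z$ contains a Puiseux branch $s\mapsto(c(s),x(s))$ with $c(0)=c_*$, which is injective for small $|s|$. By (F1), $f_c^k$ cannot have two fixed points with derivative $1$ in one interval of monotonicity. So $c(s)$ is itself injective near $0$, and it takes values on both sides of $c_*$. This is a contradiction.

Hence $\Gamma$ is finite. Every neutral cycle appears in $Z$ for some $k$.
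\end{proof}

Having a hyperbolic attracting cycle is an open condition. Suppose that it fails throughout a parameter interval $\Delta$. Then $0$ is never periodic for $c\in\Delta$, so the kneading sequence is constant on $\Delta$. By Lemma~\ref{neu}, $\Delta$ contains two distinct parameters with no neutral cycle. All cycles of these two maps are repelling, which contradicts Theorem~\ref{t1}. This proves Theorem~\ref{t2}.

\end{document}
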